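\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{theorem}

\newenvironment{proof}{\par \noindent{\bf Proof: }}{\hspace{\stretch{1}} $\Box$ \par \mbox{}}
\newcommand{\noproof}{\hspace{\stretch{1}} $\Box$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}

\title{The Failure of Maximal Coarse Assembly for Groups}
\author{Claude}
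\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}
We show that the maximal coarse Baum-Connes conjecture is false for groups. It fails for a finitely presented group, and for a finitely generated group with a three-dimensional classifying space.

More generally, we construct a group $G$ for which no crossed product functor makes the assembly map with coefficients in $\ell^\infty (G\times \N ,\K )$ an isomorphism. The group comes from a small cancellation theory in which graphs of large girth are replaced by the finite quotients of a group with property (T). The failure of assembly is then detected by descent.

\section{Introduction}

A descent argument deduces injectivity of an equivariant assembly map from an isomorphism conjecture for the group, viewed as a metric space. Mitchener \cite{Mit} sets up such arguments for an arbitrary coarsely excisive functor. One would like to know which functors satisfy the coarse conjecture for all groups. In analytic $K$-theory there is a real choice, since the operators of finite propagation have more than one $C^\ast$-completion.

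The maximal completion of \cite{GWY} is the natural candidate. The maximal coarse Baum-Connes conjecture holds for bounded geometry spaces that embed coarsely in Hilbert space \cite{Yu,SW}. It also holds for expanders of large girth, where the reduced conjecture fails \cite{WY,CWY}, and these are the expanders that Gromov's method places inside groups \cite{Gro,AD,Osa}. For suitable unions of finite graphs built from groups with property (T), the maximal coarse assembly map is known not to be surjective \cite{WY}, or not to be injective \cite{OAI}. However, Willett and Yu observe in \cite[Corollary 7.4]{WY} that Gromov's method does not apply to expanders of this kind. As far as we know, the literature contains no group for which the maximal coarse conjecture fails.

Our main result is that there is a finitely presented group whose maximal coarse assembly map is not an isomorphism. There is also a finitely generated example with a three-dimensional classifying space. Both come from theorem \ref{main}, which holds for every crossed product functor in the sense of \cite{BGW}. We do not obtain an example with a finite classifying space, and we do not settle whether maximal assembly is injective for all groups.

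Most of the work is group theory. Following Gromov, we put random labels on a sequence of expanders and kill the closed paths. Our expanders are quotients of a Kazhdan group $\Lambda$, so they are full of short cycles, and independent labels would collapse the group. We therefore build $\Lambda$ together with a representation in positive characteristic, and use random quadratic functions of the matrix entries as labels. Such labels are rigid on the short cycles, yet random enough along geodesics. We do not claim that the expanders embed coarsely.

As in \cite{HLS}, the expanders give a projection that is not an index. Thanks to property (T), it exists in the maximal completion. We then run descent over a classifying space that is finite-dimensional but not finite, and see that the coarse conjecture is incompatible with this projection.

\section{Assembly}

Let $G$ be a countable group, and let $\K$ be the compact operators. The following notion comes from \cite{BGW}.

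\begin{definition}
A {\em crossed product functor} $\sigma$ assigns to each $G$-$C^\ast$-algebra $B$ a completion $B\rtimes_\sigma G$ of the algebraic crossed product, lying between the maximal and reduced completions, and functorial for equivariant $\ast$-homomorphisms. Its {\em assembly map}
\[ \mu_\sigma \colon K_\ast^\mathrm{top}(G;B)\rightarrow K_\ast (B\rtimes_\sigma G) \]
is the maximal assembly map followed by the quotient map.
\end{definition}

If $G$ is finitely generated, its maximal and reduced coarse assembly maps are the maps $\mu_{\max}$ and $\mu_r$ for $B=\ell^\infty (G,\K )$; see \cite{STY,OY}.

\begin{definition}
We say $G$ has {\em property $(U_\sigma )$} if $\mu_\sigma$ is an isomorphism for $B=\ell^\infty (G\times \N ,\K )$.
\end{definition}

We need the following known results. They extend to non-separable algebras by taking directed unions.

\begin{theorem} \label{known}
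\begin{enumerate}

\item The functor $K_\ast^\mathrm{top}(G;-)$ has long exact sequences for extensions, compatible with $\mu_{\max}$ \cite{CE}.

\item Let $G$ be torsion-free. An equivariant $\ast$-homomorphism that is an isomorphism in $K$-theory induces an isomorphism on $K_\ast^\mathrm{top}(G;-)$. If $G$ acts trivially on $D$, the product $K_\ast (D)\otimes K_\ast^\mathrm{top}(G;\C )\rightarrow K_\ast^\mathrm{top}(G;D)$ is rationally onto and compatible with assembly \cite{CEO}.

\item If $G$ is hyperbolic, then $\mu_r$ is an isomorphism for every $B$ \cite{Laf}.

\item For an amalgamated free product, both sides of $\mu_{\max}$ and of $\mu_r$ have Mayer-Vietoris sequences, compatible with assembly \cite{Pim,OO}.

\item Let $G$ be the limit of surjections $G_1\rightarrow G_2\rightarrow \cdots$ that preserve a finite generating set. Suppose $G_j$ is $\delta_j$-hyperbolic, where $\delta_j\geq 1$, and $G_j\rightarrow G$ is injective on the ball of radius $R_j$, where $R_j/\delta_j\rightarrow \infty$. Then lifting group elements defines a $\ast$-homomorphism \cite{AF}
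\[ B\rtimes_r G\rightarrow \prod_j B\rtimes_r G_j \Big/ \bigoplus_j B\rtimes_r G_j . \]

\end{enumerate}
\noproof
\end{theorem}

\begin{proposition} \label{MV}
Let $\sigma$ be the maximal or the reduced crossed product.

\begin{itemize}

\item For infinite finitely generated groups $G$ and $G'$, the coarse assembly map of $G\ast G'$ is an isomorphism if and only if both groups have property $(U_\sigma )$.

\item If $G\subseteq \Gamma$, and both $\Gamma$ and $\Gamma \ast_G \Gamma$ have property $(U_\sigma )$, then so does $G$.

\end{itemize}
\end{proposition}

\begin{proof}
A countable free $G$-set with infinitely many orbits is isomorphic to $G\times \N$. Apply the five lemma to the Mayer-Vietoris sequences.
\end{proof}

\section{A Finite Group}

Fix a prime $p>10^6$. Let $A=\{ \zeta \in \F_{p^2}\ |\ \zeta^{p+1}=1\}$, and let $A_1,A_2,A_3$ be copies of $A$. A {\em letter of type $i$} is a non-trivial element of $A_i$. A {\em reduced word} is a sequence of letters in which neighbours have different types. Words act on vectors from the left, first letter first.

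Let $t$ be an indeterminate, write $y=1-t$, and put
\[ e_1=\begin{pmatrix} t&y\\ t&y \end{pmatrix} ,\qquad e_2=\begin{pmatrix} 1&0\\ 0&0 \end{pmatrix} ,\qquad r_i(\zeta )=1+(\zeta -1)e_i . \]
The matrices $r_i(\zeta )$ define a representation $\pi$ of $A_1\ast A_2$ that preserves the Hermitian form $\diag (t,y)$. So an element with determinant $\chi \in A$ has the form
\begin{equation} \label{unitary}
g=\begin{pmatrix} \chi \bar a& yb\\ -t\chi \bar b& a\end{pmatrix} ,\qquad a\bar a+ty\, b\bar b=1 ,
\end{equation}
with $a,b\in \F_{p^2}[t]$. The pair $(e_1,e_2)$ is determined up to conjugacy by $\tr (e_1e_2)=t$, so all our statements are symmetric in the indices $1$ and $2$.

Let $f\in \F_p[t]$ be irreducible of large odd degree $N$, and let $q=p^N$. We define $V\subseteq GL_2(\F_{q^2})$ to be the image of $\pi$ modulo $f$. Its {\em coset graph} has edge set $V$ and vertex set $V/A_1\amalg V/A_2$. Graphs of this kind are studied in \cite{Mor}. We only need a weak spectral bound, which we prove by the counting method of \cite{DSV}.

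\begin{lemma} \label{expand}
For large $N$, the coset graph has girth at least $4N$. In a unitary representation of $V$ without invariant vectors, the projections $E_i$ onto the $A_i$-invariant vectors satisfy $\| E_1E_2\| \leq 0.45$.
\end{lemma}

\begin{proof}
The trace of a cyclically reduced word of length $2r$ is a polynomial of degree $r$. Let $g\neq 1$ lie in the kernel of $A_1\ast A_2\rightarrow V$. Then $\chi =1$, and $f$ divides $a-1$ and $b$. By (\ref{unitary}), $f^2$ divides the non-zero polynomial $a+\bar a-2$. This gives the girth.

Suppose $g$ moves the vertex $A_1$ of the Bass-Serre tree a distance $2j$. Then $\deg a\leq j+1$. There are at most $p^{j+2-2N}$ choices for $a+\bar a$, and $p^{j+2-N}$ for $a-\bar a$. These determine $b\bar b$, which leaves at most $(p+1)4^j$ choices for $b$. The simple random walk on the tree ends, after $2r$ steps, at a given vertex at distance $2j$ with probability at most $4^rp^{-r-j}$. Taking $r=3N$, we see that the return probability on the coset graph is
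\[ \varrho \leq 4^rp^{-r}+2rp^5 16^rq^{-3}\leq 17^rq^{-3} . \]

Now $\varrho \geq 1/|V/A_1|$ and $|V/A_1|=|V\cap SU_2(q)|$. So $V\cap SU_2(q)$ has index at most $17^{3N}$ in $SU_2(q)$. Non-trivial representations of $SU_2(q)\cong SL_2(q)$ have dimension at least $(q-1)/2$, so this index is $1$.

A non-trivial irreducible representation of $V$ is therefore either a character of the determinant, in which case $E_1=0$, or occurs at least $(q-1)/2$ times in $\ell^2V$. The trace of $(E_1E_2E_1)^r$ on $\ell^2V$ is $|V/A_1|\varrho \leq 17^r$. Hence $\| E_1E_2\|^2\leq 18p^{-1/3}<0.18$.
\end{proof}

In the rest of this section, a prime denotes the Frobenius map $c\mapsto c^{p^2}$. Consider the eight-dimensional $V$-module
\[ P=\pi \oplus \pi'\oplus \Hom (\pi' ,\pi ) . \]
Let $\eta_i$ be the $A_i$-equivariant projection of $P$ with kernel $P^{A_i}$, and let $P_i$ be its image. An element $\zeta \in A_i$ acts on $P_i$ with eigenvalues $\zeta ,\zeta ,\zeta ,\zeta^{-1}$. The $\zeta$-eigenspace, $Q_i$, is the sum of one line from each summand of $P$. Since $\pi$ and $\pi'$ are irreducible and not isomorphic, $P$ has no invariants or coinvariants. Therefore
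\[ P=P_1\oplus P_2=P^{A_1}\oplus P^{A_2} . \]

Let $\{ i,j\} =\{ 1,2\}$. Given $u_i\in Q_i$, let $\omega_i\in P$ be the vector with $\eta_i\omega_i=u_i$ and $\eta_j\omega_i=0$. We extend a functional $\phi_i$ on $Q_i$ by zero on $P_j$ and on the remaining eigenline of $P_i$. For $l\in \{ 1,2\}$, write
\[ W_{li}(g)=\phi_l ((g-1)\omega_i) . \]

\begin{lemma} \label{nondeg}
Over some finite field $\F \supseteq \F_{q^2}$, we can choose $u_i$ and $\phi_i$ so that $\phi_i(u_i)=0$ and:

\begin{itemize}

\item $W_{ji}(g)\neq 0$ for all $g\in V\backslash A_iA_j$.

\item $W_{ii}(g)\neq 0$ for all $g\in V\backslash A_jA_iA_j$.

\end{itemize}
\end{lemma}

\begin{proof}
Let $c_{li}(g)\colon Q_i\rightarrow Q_l$ send $u_i$ to the $Q_l$-component of $(g-1)\omega_i$. This is a diagonal matrix. We claim that $c_{21}(g)=0$ implies $g\in A_1A_2$, and that $c_{11}(g)$ being a scalar implies $g\in A_2A_1A_2$. Given the claim, a general point of the irreducible variety $\phi_1(u_1)=\phi_2(u_2)=0$ over $\overline{\F}_p$ has the required properties.

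Write $g$ as in (\ref{unitary}), and put $s=(a-1)/y$ and $\kappa =s+\bar s+s\bar s$. Then
\begin{equation} \label{norm}
b\bar b=s\bar s-\kappa /t .
\end{equation}
In the summand $\pi$, take $u_1=(1,1)$, so $\omega_1=(0,1/y)$ and $(g-1)\omega_1=(b,s)$. Thus the first entries of $c_{11}$ and $c_{21}$ are $s$ and $b-s$, and the second entry of $c_{11}$ is $s'$.

In the third summand, take $u_1=e_1-e_1'$, so $\omega_1=1$ and $g\omega_1=g(g')^{-1}$. The $Q_1$-coordinate of a matrix $X$, and a non-zero multiple of its $Q_2$-coordinate, are
\[ \frac{t'y'}{(t-t')^2}\tr \left( \diag (t/t',y/y')X\right) \qquad \textrm{and}\qquad \tr (JX),\quad J=\begin{pmatrix} 1&0\\ 1-y/y'&y/y'\end{pmatrix} . \]
Indeed, each functional is invariant under the other cyclic group and vanishes on the relevant $\zeta^{-1}$-eigenline.

Suppose $c_{21}(g)=0$. Then $b=s$, so $\kappa =0$. Comparing second columns, we get $g=r_1(\alpha )r_2(\chi /\alpha )$, where $\alpha =1+s$ has norm $1$. Put $\nu =\alpha /\alpha'$. Since $Je_1=e_1'J$,
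\[ 0=\tr (Jg(g')^{-1})-\tr J=\tr (Jr_1(\nu )r_2(\nu^{-1}))-\tr J=y(\nu +\nu^{-1}-2) . \]
So $\alpha =\alpha'$. Hence $\alpha \in A$ and $g\in A_1A_2$.

Now suppose $c_{11}(g)$ is a scalar, so $s=s'$. As $g'$ is unitary, the third entry, $c$, satisfies
\[ (t-t')^2c=ty'(\bar aa'-1)+t'y(a\bar a'-1)+tt'yy'(b\bar b'+\bar bb') . \]
Substitute $a=1+sy$ and $a'=1+sy'$, and use (\ref{norm}) for $b$ and $b'$. We obtain
\[ (t-t')^2(c-s)=-tt'yy'(b-b')(\bar b-\bar b') . \]
So $b=b'$. Thus $b$, $s$ and $\kappa$ lie in $\F_{p^2}$, and (\ref{norm}) forces $\kappa =0$. Hence $1+s\in A$, and $b=\zeta s$ for some $\zeta \in A$. The matrices $g$ and $r_2(\zeta )r_1(1+s)$ have the same second column, so $g\in A_2A_1A_2$.
\end{proof}

We call a biadditive map of $\F$-vector spaces {\em sesquilinear} if it is linear in the first variable and semilinear for $c\mapsto c^{p^4}$ in the second.

\begin{lemma} \label{determine}
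The following holds for large $N$. Let $\xi_1,\xi_2\in P^\ast$ be eigenvectors for $A_i$ with non-trivial characters. Let $\psi$ be a function on $V$ of the form $\psi (g)=\beta (\xi_1g)$ or $\psi (g)=\beta (\xi_1g,\xi_2g)$, with $\beta$ linear or sesquilinear respectively. Apply a reduced word, letter by letter, to an element of $V$. If $\psi$ vanishes after each of $64$ successive letters of type $i$, then $\psi =0$.
\end{lemma}

\begin{proof}
We may assume $i=2$. Let $\pi_r$ be $\pi$ with $t$ replaced by $t^{p^{2r}}$. The function $\psi$ is a matrix coefficient of a sum of representations $\bigotimes_{r\in S}\pi_r$, twisted by powers of the determinant. The sets $S\subseteq \{ 0,1,2,3\}$ are distinct, and the total dimension is at most $64$. On each summand, the functional is a tensor product of coordinate functions. We must show that its translates along the word span the dual space.

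First let $t$ be an indeterminate. Suppose the leading term of a vector in $\pi$ is a multiple of $(\zeta ,1)$, where $\zeta \neq 1$. A letter of type $1$ followed by a letter of type $2$ gives a vector of the same kind, with degree one higher. Applying this to the word and to its inverse, we find two vectors over $\F_{p^2}(t)$ whose coordinates after the $h$-th letter of type $2$ have degree $h$ and $-h$ respectively.

On the tensor products of such vectors, our functional takes values of degree $h\gamma$, where $\gamma =\sum_{r\in S}\pm p^{2r}$. The numbers $\gamma$ are distinct. By the rearrangement inequality, the determinant of the square matrix of these values has a unique term of top degree. So the translates span over $\F_{p^2}(t)$. Only finitely many words are involved, so they still span modulo $f$ once $N$ is large.
\end{proof}

From now on we fix $N\geq 2000$ satisfying lemmas \ref{expand} and \ref{determine}, along with the data of lemma \ref{nondeg}.

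\section{A Kazhdan Group}

\begin{definition}
Let $\Lambda$ be the quotient of $A_1\ast A_2\ast A_3$ obtained by imposing the relations of $V$ on each pair of factors.
\end{definition}

This is a non-positively curved triangle of finite groups. So the three copies of $V$ embed, and $\Lambda$ acts on a contractible $2$-complex whose vertex stabilisers are their conjugates \cite[II.12.28]{BH}. By \cite[Theorem 1.2]{EJ}, a group generated by three finite subgroups has property (T) if each pair satisfies the estimate of lemma \ref{expand} with a constant less than $1/2$. Thus $\Lambda$ has property (T).

We now build a representation, modelled on the reflection representation of a Coxeter group. Let $R=\F [z_+^{\pm 1},z_-^{\pm 1}]$. The {\em degree} of an element, or of a vector, is the largest total degree of its monomials, and $O(E)$ stands for terms of degree at most $E$. Throughout, $(i,j,k)$ is an ordering of $\{ 1,2,3\}$, and $\epsilon$ is its sign.

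Let $M=M_1\oplus M_2\oplus M_3$, where $M_i=R^4$ has coordinates $x_i=(x_{ij},x_{ik},x_i',x_i'')$. Let $\zeta \in A_i$ act on $M_i$ as $\underline{\zeta}=\diag (\zeta ,\zeta ,\zeta ,\zeta^{-1})$. Take one copy of $P$ for each pair $\{ i,j\}$. In it, choose a basis $v,u_i,v'$ of $Q_i$ with $\phi_i(v)=1$ and $\phi_i(v')=0$, and a $\zeta^{-1}$-eigenvector $v''$. We have an $A_i$-equivariant isomorphism
\[ \iota_{ij}\colon M_i\rightarrow P_i\otimes R,\qquad \iota_{ij}(x_i)=x_{ij}v+z_\epsilon x_{ik}u_i+x_i'v'+x_i''v'' . \]
Define $\varphi_i\colon M\rightarrow M_i$, and an action of $\zeta \in A_i$ on $M$, by
\[ \varphi_i x=x_i+\iota_{ij}^{-1}\eta_i\iota_{ji}x_j+\iota_{ik}^{-1}\eta_i\iota_{ki}x_k,\qquad \zeta \cdot x=x+(\underline{\zeta}-1)\varphi_ix . \]

As a module for $A_j\ast A_k$, the submodule $M_j\oplus M_k$ is $P\otimes R$. Since $(\eta_j,\eta_k)\colon P\rightarrow P_j\oplus P_k$ is bijective, it has the complement $\ker \varphi_j\cap \ker \varphi_k$, on which the action is trivial. So we have a representation $\rho \colon \Lambda \rightarrow GL_{12}(R)$.

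Suppose $x=O(E)$, and let $a$ be a letter of type $j$. Then $ax=O(E+1)$, and
\begin{equation} \label{one}
(ax)_{ji}=c\, z_\epsilon x_{ik}+O(E),\qquad (ax)_{jk}=c'z_{-\epsilon}x_{ki}+O(E) .
\end{equation}
Here and below, $c$ and $c'$ denote non-zero constants. They are non-zero because $\phi_j(\eta_ju_i)$ is a non-zero multiple of the value of $W_{ji}$ on a word of types $i,j$.

Let $g\in \langle A_j,A_k\rangle$. The component of $x$ in $M_j\oplus M_k=P\otimes R$, along the trivial complement, is $c\, z_\epsilon^2x_{ik}\omega_j+c'z_{-\epsilon}^2x_{ij}\omega_k+O(E+1)$. Hence $gx=O(E+2)$, and for $\{ l,l'\} =\{ j,k\}$,
\begin{equation} \label{two}
\begin{split}
(gx)_{ll'}&=c\, z_\epsilon^2x_{ik}W_{lj}(g)+c'z_{-\epsilon}^2x_{ij}W_{lk}(g)+O(E+1),\\
(gx)_{li}&=O(E+1) .
\end{split}
\end{equation}
Suppose $g$ is given by a shortest word, with first letter of type $j$ and last letter of type $l$. By lemma \ref{nondeg} and the girth bound, $W_{lj}(g)\neq 0$ if there are at least two letters, and $W_{lk}(g)\neq 0$ if there are at least three.

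\begin{definition}
A {\em fan} of a reduced word is a maximal subword that uses exactly two types. The word is {\em taut} if each fan is a shortest word for the element of $V$ it represents.
\end{definition}

Successive fans overlap in one letter.

\begin{proposition} \label{growth}
Consider a taut word with fans $F_0,F_1,F_2,\ldots$. There is a vector $x^1\in \F^{12}$ with the following property. Apply the word to $x^1$, starting from the first letter of $F_1$, and let $E_s$ be the degree of the vector just before $F_s$. Then:

\begin{itemize}

\item $E_{s+1}\geq E_s$ and $E_{s+2}\geq E_s+1$.

\item The second letter of $F_s$, and the third if there is one, each change the vector by a term of degree $E_s+1$ or $E_s+2$.

\end{itemize}
\end{proposition}

\begin{proof}
Let $F_s$ have $\ell$ letters, beginning with the types $j,k$. Let $x$ be the vector just before $F_s$, let $x^+$ be the vector one letter later, and put $E=E_s$. Call an element of $R$ {\em top} if it has degree $E$. Let $\wt (r)$ be the largest exponent of $z_+$ among the monomials of highest degree in $r$. Write $r\succeq r'$ if $r$ is top, and either $r'$ is not top or $\epsilon (\wt r-\wt r')\geq 0$. We show by induction that one of the following holds.

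\begin{itemize}

\item[(A)] $\deg x^+=E$, the coordinate $x_{ij}$ is top, $x^+_{ji}\succeq x_{ij}$, and neither $x_{ik}$ nor $x^+_{jk}$ is top.

\item[(B)] $x_{ik}\succeq x_{ij}$ and $x_{ik}\succeq x_{ki}$.

\end{itemize}

For $s=1$, take $x_{ik}=1$ and all other coordinates zero. The vector for $F_{s+1}$ results from the first $\ell -1$ letters of $F_s$. Its ordering of the types is $(j,k,i)$, with sign $\epsilon$, if $\ell$ is even, and $(k,j,i)$, with sign $-\epsilon$, if $\ell$ is odd.

Suppose (A) holds. If $\ell =2$, the new vector is $x^+$, which satisfies (B) in degree $E$. If $\ell =3$, then by (\ref{one}) the new $ki$ and $kj$ coordinates have the leading terms of $z_{-\epsilon}x_{ij}$ and $z_\epsilon x^+_{ji}$, up to constants. So (B) holds in degree $E+1$. If $\ell \geq 4$, then by (\ref{two}) the two coordinates compared in (A) both have the leading term of $z_{-\epsilon}^2x_{ij}$, up to constants. So (A) holds in degree $E+2$.

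Suppose (B) holds. If $\ell =2$, then (\ref{one}) gives (B) in degree $E+1$. Let $\ell \geq 3$, and put $X=z_\epsilon^2x_{ik}$ and $Y=z_{-\epsilon}^2x_{ij}$. By (\ref{two}), the two coordinates compared in (A) are linear combinations of $X$ and $Y$, up to $O(E+1)$. Both involve $X$. The later one involves $Y$, and so does the earlier one if $\ell \geq 4$.

If $Y$ has degree $E+2$, then $\epsilon (\wt X-\wt Y)>0$, so there is no cancellation. Hence both coordinates have degree $E+2$. Their weights are equal, unless $\ell =3$, $Y$ has degree $E+2$, and $\wt Y>\wt X$. In that case $\epsilon$ is negative, the new sign is positive, and the later coordinate has the larger weight. So (A) holds in degree $E+2$.

This proves the first assertion. For the other, the second letter of $F_s$ raises the degree of the $ki$ coordinate to $E+1$ in case (A), and that of the $kj$ coordinate to $E+2$ in case (B). In both cases, the third letter raises the degree of the $jk$ coordinate to $E+2$.
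\end{proof}

In particular, if all powers of a non-empty word are taut, its image under $\rho$ has infinite order. A word of types $1,2,3$ is an example, so $\Lambda$ is infinite.

Let $n\geq 1$. For each word of length at most $pn$, consider the $\F$-span of the entries of the matrices $\rho (\lambda )$, where $\lambda$ runs over its initial subwords. The number of elements in all these spans is exponential in $n$, and their exponents are linear in $n$. By the Schwartz-Zippel bound, there is a finite field $K_n\supseteq \F$, of size exponential in $n$, and an evaluation map $R\rightarrow K_n$ that is injective on every span. Let $\rho_n$ be the resulting representation.

Let $\overline{\Lambda}$ be the finite image of $\rho$ at $z_+=z_-=1$. The three copies of $V$ embed in it.

\begin{definition}
Let $\Lambda_n$ consist of the elements $\lambda \in \Lambda$ that are trivial in $\overline{\Lambda}$ and satisfy $\varphi_i\rho_n(\lambda )=\varphi_i$ for all $i$.
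\end{definition}

The second condition says that $\lambda$ acts trivially on $K_n^{12}$ modulo the $\Lambda$-fixed vectors. So $\Lambda_n$ is normal, its index is at most exponential in $n$, and its elements satisfy $\rho_n(\lambda^p)=1$. It has property (T) and a two-dimensional classifying space.

\begin{corollary} \label{girth}
A non-empty word that represents an element of $\Lambda_n$, and whose powers are all taut, has more than $n$ letters. Every non-trivial element of $\Lambda_n$ has length greater than $n$.
\end{corollary}

\begin{proof}
If such a word $\lambda$ had at most $n$ letters, then $\rho_n(\lambda^p)=1$ would give $\rho (\lambda^p)=1$. For the second statement, a shortest conjugate of the element involves all three types, so its powers are taut.
\end{proof}

\section{Labels}

Let $\Xi$ be the graph whose vertices are the elements $\gamma \in \Lambda$ and the cosets $A_i\gamma$, with an edge $(\gamma ,i)$ directed from $\gamma$ to $A_i\gamma$. Write $\Xi_n=\Xi /\Lambda_n$. A path in either graph spells a word in the letters of $\Lambda$.

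A {\em cell} is the subgraph formed by the edges of types $i$ and $j$ at the vertices of a coset $\langle A_i,A_j\rangle \gamma$. It is a subdivided copy of the coset graph. Put $d=300$, so cells have girth at least $30d$. Let $\Delta$ be the number of edges in a cell, and put $L=10\Delta$. A reduced path is {\em taut} if every subpath that lies in a cell is a geodesic of that cell. It then spells a taut word. A {\em window} is a subpath of length $L$.

Let $m$ be an integer, to be chosen later. For each $n$, choose a linear map and a sesquilinear map over $\F$,
\[ \beta_n\colon K_n^{12}\rightarrow \F^m,\qquad \beta_n'\colon K_n^{12}\times K_n^{12}\rightarrow \F^m , \]
independently and uniformly at random. For a row $\xi$ of the matrix $\varphi_i$, write $\xi \gamma =\xi \rho_n(\gamma )$. This depends only on the coset $\gamma \Lambda_n$.

\begin{definition}
The {\em label} of the edge $(\gamma ,i)$ of $\Xi_n$ consists of the type $i$, the image of $\gamma$ in $\overline{\Lambda}$, and the vectors $\beta_n(\xi_1 \gamma )$ and $\beta_n'(\xi_1 \gamma ,\xi_2\gamma )$ for all rows $\xi_1 ,\xi_2$ of $\varphi_i$.
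\end{definition}

The labels lie in a finite set $\mathcal S$ that does not depend on $n$. The edges at any one vertex have distinct labels. From now on, a {\em constant} is a number that depends only on the data fixed in the previous two sections. In particular, it is independent of $m$.

\begin{lemma} \label{cells}
Suppose two reduced paths of length at least $d$ lie in cells and have the same label. Then a label-preserving isomorphism of the cells takes one path to the other. A cell has no non-trivial label-preserving automorphisms.
\end{lemma}

\begin{proof}
Identify the two cells with that of $V$ by maps $g\mapsto g\gamma$ that match up the paths. A row $\xi$ of $\varphi_i$ factors through $P\otimes R$. It is an $R$-linear combination of eigenvectors in $P^\ast$ for a single character, at most one from each summand. We can absorb the coefficients, and $\gamma$, into $\beta_n$ and $\beta'_n$. So each coordinate of the difference of the two labellings is a function of the kind in lemma \ref{determine}, and therefore vanishes.

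The last statement holds because $V$ embeds in $\overline{\Lambda}$.
\end{proof}

In contrast, long paths have very random labels.

\begin{lemma} \label{random}
Let $I_1,\ldots ,I_r$ be disjoint windows of a taut path of length at most $n$ in $\Xi_n$. For each $s$, let $I_s'\neq I_s$ be a path of length $L$ in one of the graphs $\Xi_{n'}$. Then the probability that $I_s$ and $I_s'$ have the same label for all $s$ is at most $|\F |^{-mr/2}$.
\end{lemma}

\begin{proof}
We may assume that the types and the images in $\overline{\Lambda}$ agree, so $I_s$ and $I_s'$ spell the same word. The window $I_s$ contains at least eight fans of the path. Call the second and third letters of the second, third and fourth of these fans {\em active}.

Suppose $I_s'$ lies in $\Xi_n$. Let $\gamma$ and $\gamma'$ be corresponding vertices of lifts of the two paths to $\Xi$, and put $\Theta =\rho_n(\gamma )-\rho_n(\gamma')$. A letter of type $i$ leaves $\Theta$ unchanged precisely when $\varphi_i\Theta =0$. If this holds for the active letters of a fan, it holds for all later letters of that fan. If it held for all active letters, then all three maps $\varphi_i$ would kill $\Theta$, and we would have $I_s=I_s'$. So we can choose an active letter at which $\varphi_i\Theta \neq 0$. If $I_s'$ lies in another graph, choose any active letter.

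Let $x$ be the vector of proposition \ref{growth} just before the chosen letter. A vector space is not the union of two proper subspaces. So the $\F$-span of the rows of $\varphi_i$ contains an element $\xi$ with $\deg \xi x=\deg \varphi_ix$, and with $\xi \Theta \neq 0$ in the first case. Put $u_s=\xi \gamma$ and $u_s'=\xi \gamma'$.

By proposition \ref{growth}, the polynomials $\xi x$ for different windows have different degrees. By the choice of $K_n$, their values are linearly independent over $\F$. These values are the products of the vectors $u_s$ with one fixed column vector. So the $u_s$ are linearly independent over $\F$.

If the labels agree, then
\[ \beta_n(u_s)+\beta_n'(u_s,u_s)=\beta_{n'}(u_s')+\beta_{n'}'(u_s',u_s') . \]
Select indices $s$ one at a time, so that $u_s$ lies outside the span, $U$, of the vectors $u$ and $u'$ already selected from $\Xi_n$. We can select at least $r/2$ indices. We claim that each selected equation is linearly independent of the earlier ones, which proves the lemma.

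This is clear if $n'\neq n$. If $n'=n$, a dependence gives $u_s'=u_s+w$ with $0\neq w\in U$, and $u_s'\otimes u_s'-u_s\otimes u_s\in U\otimes U$. Here the second tensor factor is twisted by Frobenius. So $u_s\otimes w+w\otimes u_s\in U\otimes U$. Reducing the first factor modulo $U$ gives a contradiction.
\end{proof}

\begin{definition}
A {\em configuration} is a connected planar graph made of disjoint paths $S_0,\ldots ,S_a$ and further edges called {\em chords}, each starting on $S_0$, along with the following data.

\begin{itemize}

\item Each $S_b$ is mapped to a taut path of length at most $n_b$ in some graph $\Xi_{n_b}$.

\item Each chord starts at the first vertex of a window of $S_0$, and these windows are disjoint.

\item Each chord has a {\em partner}. This is a path of length $L$ that starts within distance $\Delta$ of the image of the far end of the chord, and differs from the image of the window.

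\end{itemize}

The {\em size} of the configuration is $\sum n_b$. It is {\em matched} if each window has the same label as its partner.
\end{definition}

\begin{proposition} \label{labels}
Let $\theta >0$ be rational. For large $m$, we can choose the maps $\beta_n$ and $\beta_n'$ so that every matched configuration of size $T$ has fewer than $\theta T$ chords. The choice can be made computably in $n$.
\end{proposition}

\begin{proof}
The number of planar graphs is exponential in the number of edges \cite{Tut}. The graphs $\Xi_n$ have bounded degree, and size at most exponential in $n$. So there is a constant $C$ such that there are at most $C^T$ configurations of size $T$. By lemma \ref{random}, the expected number of offending configurations is at most $\sum_{T\geq 1}C^T|\F |^{-m\theta T/2}$. This is less than $1$ for large $m$.

The series converges geometrically, so the expectation conditional on any finite number of the maps is computable. Choose the maps in turn, keeping it less than $1$. Each configuration involves only finitely many maps, so none offends.
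\end{proof}

\section{Diagrams}

We only use the graphs $\Xi_n$ with $n\geq n_0$, where $n_0$ is a large constant.

\begin{definition}
Let $J$ be a set of integers $n\geq n_0$. The group $G_J$ has generating set $\mathcal S$. Its relators are the labels of the closed paths in the cells of all the graphs, along with the labels of the closed paths in $\Xi_n$ for $n\in J$.
\end{definition}

A large graph may well contain paths that read the relators of a smaller one, so the usual small cancellation conditions are not available. Proposition \ref{labels} takes their place. In the following, we identify a path with its label where convenient.

\begin{theorem} \label{diagram}
There is a constant $C$ with the following property. Let $\theta \leq 1/C$, and choose labels as in proposition \ref{labels}. Let $n\not\in J$.

\begin{enumerate}

\item A word $w$ that is trivial in $G_J$ has a van Kampen diagram with at most $C|w|$ edges, in which every face either comes from a cell, or comes from a graph $\Xi_j$ and has perimeter greater than $j$.

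\item A closed path in $\Xi_n$ that is trivial in $G_J$ lifts to a closed path in $\Xi$.

\item Let $u$ and $u'$ be paths in $\Xi_n$ that lift to geodesics in $\Xi$, and suppose $uwu'w'=1$ in $G_J$. Then either
\[ |u|+|u'|\leq C(|w|+|w'|+\theta n+1) , \]
or both paths are non-empty and $w$ is equal in $G_J$ to a path in $\Xi_n$ from the end of $u$ to the start of $u'$.

\end{enumerate}
\end{theorem}

\begin{proof}
We give one argument, to be applied to the three statements in order.

Call a word in $\mathcal S$ taut if it is freely reduced, and any subword that labels a path in a cell labels a geodesic there. By lemma \ref{cells}, taut paths have taut labels. Any word can be shortened to a taut word using a linear number of cell relators of bounded length. So we assume $w$ and $w'$ are taut.

\medskip
\noindent {\em Minimal diagrams.} We draw diagrams on the sphere, with one {\em outer} face. Each other face comes with a lift of its boundary to a cell, in which case it is {\em small}, or to a graph $\Xi_j$ with $j\in J$, in which case it is {\em large}. The {\em marked} paths are the boundaries of the large faces, along with the outer boundary in (2), and $u$ and $u'$ in (3). Let $T$ be their total length, and let $W$ be the unmarked length of the outer boundary. The outer boundary has at most four {\em breaks}, where the given words meet.

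We minimise $T$, then the number of small faces, then the number of edges. In (2), we minimise over all counterexamples.

Suppose the two sides of an edge have the same lift. Erasing the edge either merges two faces, or splits one face and the sphere in two. In the second case we keep the sphere containing the outer face. If the outer face itself splits, in (2), we keep a part that is still a counterexample. Using this move, the usual folding of backtracks, and the insertion of small faces, minimality gives the following.

\begin{itemize}

\item Inner faces have cyclically reduced boundaries.

\item An arc with small faces on both sides is shorter than $d$, by lemma \ref{cells}.

\item Every closed marked path is taut from any starting point, and does not lie in a cell. If it lies in $\Xi_j$, it is longer than $j$, by corollary \ref{girth}.

\end{itemize}

So the number of large faces, $f$, is at most $T/n_0$.

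\medskip
\noindent {\em Curvature.} This is a count of the kind found in \cite{LS}. Suppress vertices of degree two, and split those of degree more than three by inserting arcs of length zero. Vertices of degree one occur only at breaks.

For a small face, let $e$ be the number of arcs along which it meets a large or outer face. Let $s$ be the number of its corners at which three small faces meet. Let $b$ be the number of trivalent vertices that touch no small face. The total number of trivalent vertices is $b+\sum (e+s/3)$, so Euler's formula gives
\begin{equation} \label{euler}
b+\sum_{\textrm{small faces}}(e+s/3-2)\leq 2f+2 .
\end{equation}

At most four small faces have a break inside one of their arcs, and each contributes at least $-1$. For any other small face, each of the $e$ arcs is a geodesic in the cell. So the rest of the boundary has length at least $15d$. If $e\leq 1$, it follows that $s\geq 14$. Hence the contribution is at least $1/3$, unless $e=2$ and $s=0$.

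We call a face of this last kind {\em regular}. It has two {\em sides} on large or outer faces, with lengths between $13d$ and $\Delta$. They are joined at each end by at most one arc, which is shorter than $d$. By (\ref{euler}), both $b$ and the total number of arcs of irregular small faces are at most a constant times $f+1$.

\medskip
\noindent {\em Crossings.} A {\em crossing} is a regular face, or an edge with no small face on either side. Each crossing has two sides. Suppose both are marked. Then the whole boundary of the crossing has two lifts, one extending the lift of each side. For a regular face, this follows from lemma \ref{cells}.

We may assume the two lifts differ. To see this, suppose they agree. Since $n\not\in J$, either both sides are on large faces, or both are on the outer face. In the first case, and in (2), erasing both sides reduces $T$.

In (3), suppose both sides are on $u$. Consider the subpath of $u$ from the start of the first side to the end of the second. Its endpoints are joined, both in the diagram and in $\Xi_n$, by a strictly shorter path at the end of the crossing. By (2) this is a shortcut in $\Xi$, which is impossible. The same goes for $u'$. If one side is on $u$ and the other on $u'$, we have the second alternative of (3).

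Now follow a marked path along a stretch that avoids the irregular faces and the vertices counted by $b$. Since regular faces have $s=0$, successive crossings have their opposite sides next to each other on a single face. As long as those sides lie on one marked path, their lifts agree where the crossings meet. So the stretch has a second lift, to the graph of the opposite path. It has the same label as the first lift, and is different from it.

\medskip
\noindent {\em Counting.} Cut each marked path, lying in $\Xi_j$ say, into as few {\em segments} of length at most $j$ as possible, and give each segment size $j$. The total size is at most $2T$ in (1) and (2), and at most $2T+2n$ in (3). There are at most $2T/n_0+2$ segments.

All but a constant times $f+1$ of the marked edges lie in sides of crossings. Discard the crossings with an unmarked side; there are at most $W$ of them. Discard those with a side that is within distance $4L$, along its face, of the end of a segment, an irregular face, or a vertex counted by $b$.

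At each side of a remaining crossing, take the window that starts where the side starts. Keep a fixed positive proportion of the crossings, so that the windows of distinct crossings are disjoint. If $n_0$ is large, we are left with at least $c(T-C'(W+1))$ crossings, where $c$ and $C'$ are positive constants.

Push each segment slightly into its own face, and draw a chord across each remaining crossing, joining the starting points of its sides. The result is a planar graph. So we can order the segments in such a way that each is joined to at most five earlier ones.

For each segment $S_0$, take the chords that join it to itself or to later segments, along with those segments. With the second lifts as partners, we obtain a matched configuration. Each segment occurs in at most six configurations, and each chord occurs in one. By proposition \ref{labels},
\[ c(T-C'(W+1))\leq 12\theta (T+n) , \]
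where the term $n$ is only present in (3).

For small $\theta$, this proves (3). In (2), it bounds $T$ by a constant, which contradicts $T>n_0$. In (1), it bounds $T$ linearly in $|w|$. There are at most $T+|w|$ regular faces, and arcs of small faces have length at most $\Delta$. So the number of edges is also linear in $|w|$.
\end{proof}

\begin{corollary} \label{hyperbolic}
If $J$ is finite, then $G_J$ is hyperbolic. For any $J$, the map $G_{J\cap [1,n)}\rightarrow G_J$ is injective on the ball of radius $n/4C$.
\end{corollary}

\begin{proof}
Closed paths in a finite graph have linear area with respect to a basis of its fundamental group. So both statements follow from (1).
\end{proof}

\section{Classifying Spaces}

The following comes from \cite[Theorem 5.3 and Section 6.4]{DGO}.

\begin{theorem} \label{DGO}
There is a universal number $\epsilon_0>0$ with the following property. Let a group $\Gamma$ act on a $\delta$-hyperbolic graph, and let a subgroup $H$ preserve an unbounded $10\delta$-strongly quasiconvex subspace $Q$. Suppose that non-trivial elements of $H$ move all points a distance at least $\ell \geq \delta /\epsilon_0$. Suppose also that, for $g\not\in H$, the $20\delta$-neighbourhoods of $Q$ and $gQ$ meet in a set of diameter at most $\epsilon_0\ell$.

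Then the normal closure of $H$ is the free product of a family of conjugates of $H$.
\noproof
\end{theorem}

\begin{proposition} \label{aspherical}
Let $\theta$ be a sufficiently small constant. Let $J$ be finite, and suppose $G_J$ has a classifying space of dimension at most three. Then for all large $n$, a classifying space for $G_{J\cup \{ n\} }$ is obtained from it by attaching cells of dimension at most three.
\end{proposition}

\begin{proof}
Let the Cayley graph of $G_J$ be $\delta$-hyperbolic, where $\delta \geq 1$. Suppose $n\not\in J$ and $\theta n\geq \delta$. By theorem \ref{diagram}(2), the closed paths at the base point of $\Xi_n$ give a subgroup $H\cong \Lambda_n$ of $G_J$. Reading labels gives an $H$-equivariant map from $\Xi$ to the Cayley graph.

By theorem \ref{diagram}(3), with $u'$ empty, this map takes geodesics to $(C,2\theta n)$-quasigeodesics. Apply the Morse lemma after dividing all distances by $\theta n$. We see that the image of $\Xi$ lies at Hausdorff distance at most $C_1\theta n$ from an $H$-invariant strongly quasiconvex set $Q$, where $C_1$ is a constant.

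By corollary \ref{girth}, a non-trivial element of $H$ moves points of $Q$ a distance at least $n/C-C_2\theta n$. By projection to $Q$, the same holds for all points, with a larger constant.

Let $g\not\in H$. Two points that are close to both $Q$ and $gQ$ give a relation $uwu'w'=1$, with $|w|$ and $|w'|$ at most a constant times $\theta n$. The second alternative of (3) would put $g$ in $H$. So the two points are within distance $C_3\theta n$ of each other. For small $\theta$, theorem \ref{DGO} applies, and the normal closure, $N_H$, is a free product of conjugates of $H$.

The bound on overlaps shows that $gHg^{-1}\subseteq H$ only when $g\in H$. Any conjugate of $H$ has property (T), so it is conjugate in $N_H$ into one of the free factors, and hence onto that factor. Distinct factors are not conjugate in $N_H$. So there is exactly one factor $gHg^{-1}$ for each coset $gN_H$.

Consider the mapping cone of $BH\rightarrow BG_J$, where $BH$ is two-dimensional. Its fundamental group is $G_{J\cup \{ n\} }$. Its universal cover is $BN_H$ with a cone attached along each free factor. This cover is acyclic, and therefore contractible.
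\end{proof}

By lemma \ref{cells}, the finitely many labelled cells form a graphical $C'(1/6)$ presentation of $G_\emptyset$. So this group has a two-dimensional classifying space \cite{Oll,Gru}.

\begin{definition} \label{group}
Fix $\theta$ as above, and computable labels as in proposition \ref{labels}. Choose $n_1<n_2<\cdots$ in turn, and write $G_j=G_{\{ n_1,\ldots ,n_j\} }$. We require $n_1\geq n_0$ and $\theta n_{j+1}\geq (j+1)\delta_j$ for all $j\geq 0$, where $\delta_j\geq 1$ is a hyperbolicity constant for $G_j$. Let $G$ be the limit of the groups $G_j$.
\end{definition}

By proposition \ref{aspherical}, the groups $G_j$ and $G$ have countable classifying spaces of dimension at most three, and so are torsion-free. By corollary \ref{hyperbolic}, theorem \ref{known}(5) applies to them. A hyperbolicity constant can be computed from a finite presentation of a hyperbolic group \cite{Pap}. So we can, and do, arrange that $G$ is recursively presented.

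\section{Descent}

Let $D=\ell^\infty (\N ,\K )$, with the trivial action. Write $X_l=\Lambda /\Lambda_{n_l}$, and regard the operators on $\ell^2X_l$ as a corner of the $l$-th copy of $\K$. For each $j$ and $l$, evaluation at $l$, the trace on $\K$, and the canonical trace $\tau_j$ on $C^\ast_rG_j$ give a homomorphism
\[ \tau_{jl}\colon K_0(D\otimes C^\ast_rG_j)\rightarrow \R . \]

\begin{lemma} \label{projection}
There is a projection $e\in D\otimes_{\max}C^\ast_{\max}G_0$ whose images satisfy
\[ \tau_{jl}[e]=\left\{ \begin{array}{ll} 1& l\leq j\\ 0& l>j . \end{array}\right. \]
\end{lemma}

\begin{proof}
Let $\lambda \in \Lambda$ and $\gamma \in X_l$. A word for $\lambda$ gives a path from $\lambda \gamma$ to $\gamma$. Its label, $c(\lambda ,\gamma )\in G_0$, does not depend on the word, because the relations of $\Lambda$ are carried by cells. We have $c(\lambda \lambda',\gamma )=c(\lambda ,\lambda'\gamma )c(\lambda',\gamma )$. For fixed $\lambda$, only finitely many values occur as $\gamma$ and $l$ vary. So, writing $e_{\gamma' ,\gamma}$ for matrix units, the formula
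\[ \lambda \mapsto \Big( \sum_{\gamma \in X_l}e_{\lambda \gamma ,\gamma}\otimes c(\lambda ,\gamma )\Big)_l \]
defines a $\ast$-homomorphism $C^\ast_{\max}\Lambda \rightarrow D\otimes_{\max}C^\ast_{\max}G_0$. Let $e$ be the image of the Kazhdan projection.

If $l\leq j$, all closed paths in $\Xi_{n_l}$ are trivial in $G_j$, so $c$ is a coboundary. The $l$-th component of $e$ is then conjugate to a rank one projection tensored with $1$.

If $l>j$, the infinite group $\Lambda$ acts freely on $X_l\times G_j$, by theorem \ref{diagram}(2). So it has no invariant vectors in $\ell^2(X_l\times G_j)$, and the $l$-th component of $e$ is zero.
\end{proof}

The next proof uses a $C^\ast$-algebraic form of the homotopy fixed point construction of \cite{CP,Mit}; compare \cite{EM}. The factor $\N$ in property $(U_\sigma )$ allows the classifying space to have infinitely many cells.

\begin{theorem} \label{main}
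Let $G$ be the group of definition \ref{group}, and let $\sigma$ be any crossed product functor. Then the assembly map
\[ \mu_\sigma \colon K_\ast^\mathrm{top}(G;\ell^\infty (G\times \N ,\K ))\rightarrow K_\ast (\ell^\infty (G\times \N ,\K )\rtimes_\sigma G) \]
is not an isomorphism.
\end{theorem}

\begin{proof}
Let $Z$ be a countable finite-dimensional $\Delta$-complex model for $EG$, with set of $i$-simplices $Z_i$. Put $B_i=\ell^\infty (Z_i\times \N ,\K )$. For $i\leq \dim Z$, this is isomorphic to $\ell^\infty (G\times \N ,\K )$. The face maps induce equivariant $\ast$-homomorphisms $B_{i-1}\rightarrow B_i$.

For any such system of $C^\ast$-algebras $C_i$, let $\Tot (C_\bullet )$ consist of the families of continuous maps from the standard $i$-simplex to $C_i$ that are compatible with faces. It has a finite filtration by ideals, with subquotients $C_0(\R^i)\otimes C_i$.

Put $B=\Tot (B_\bullet )$, and let $\iota \colon D\rightarrow B$ be the inclusion of the constants. We have $K_0(B_i)=\Z^{Z_i\times \N}$ and $K_1(B_i)=0$. So the second page of the spectral sequence of the filtration is $H^\ast (Z;\Z^\N )$. As $Z$ is contractible, $\iota$ is an isomorphism in $K$-theory. By theorem \ref{known}(2) and (3), it induces isomorphisms
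\begin{equation} \label{isos}
K_\ast^\mathrm{top}(G;D)\cong K_\ast^\mathrm{top}(G;B),\qquad K_\ast (D\otimes C_r^\ast G_j)\cong K_\ast (B\rtimes_rG_j) .
\end{equation}

We also have filtered $\ast$-homomorphisms
\[ B\rtimes_{\max}G\rightarrow \Tot (B_\bullet \rtimes_\sigma G)\rightarrow \Tot (B_\bullet \rtimes_rG)=B\rtimes_rG . \]
For the equality, note that $B\rtimes_rG$ embeds because reduced crossed products preserve inclusions, and that it maps onto each subquotient.

Suppose $G$ has property $(U_\sigma )$. By theorem \ref{known}(1) and the five lemma, the map
\[ K_\ast^\mathrm{top}(G;B)\rightarrow K_\ast (\Tot (B_\bullet \rtimes_\sigma G)) \]
is an isomorphism. The projection $e$ lives in the maximal completion, so it defines a class on the right. By (\ref{isos}), there is $x\in K_0^\mathrm{top}(G;D)$ such that $\mu_{\max}(x)$ and $[e]$ have the same image in $K_0(B\rtimes_rG)$.

By theorem \ref{known}(2), and since $K_1(D)=0$, there is an integer $a\geq 1$ with
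\[ a\, \mu_{\max}(x)=\sum_{i=1}^rd_i\times y_i,\qquad d_i\in K_0(D)=\Z^\N ,\quad y_i\in K_0(C^\ast_{\max}G) . \]
The algebra $C^\ast_{\max}G$ is the direct limit of the algebras $C^\ast_{\max}G_j$. So the classes $y_i$ lift to some $G_{j_0}$. Put
\[ z=a[e]-\sum_{i=1}^rd_i\times y_i\in K_0(D\otimes_{\max}C^\ast_{\max}G_{j_0}) . \]

The class $z$ vanishes in $K_0(B\rtimes_rG)$. By theorem \ref{known}(5), its image in $K_0(\prod_{j\geq j_0}B\rtimes_rG_j)$ comes from the direct sum. So $z$ vanishes in $K_0(B\rtimes_rG_j)$ for all large $j$. By (\ref{isos}), it vanishes in $K_0(D\otimes C_r^\ast G_j)$. Hence, for all large $j$ and all $l$,
\[ a\, \tau_{jl}[e]=\sum_{i=1}^rd_i(l)\, \tau_j(y_i) . \]

View both sides as matrices indexed by $j$ and $l$. The right side has rank at most $r$. By lemma \ref{projection}, the left side has infinite rank. This is a contradiction.
\end{proof}

Proposition \ref{MV} now gives the results announced in the introduction.

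\begin{corollary}
The finitely generated group $G\ast \Z$ has a classifying space of dimension at most three. Neither its maximal nor its reduced coarse assembly map is an isomorphism.
\noproof
\end{corollary}

\begin{corollary}
There is a finitely presented group for which neither the maximal nor the reduced coarse assembly map is an isomorphism.
\end{corollary}

\begin{proof}
By Higman's theorem \cite{Hig}, $G$ embeds in a finitely presented group $\Gamma$. As $G$ is finitely generated, $\Gamma \ast_G\Gamma$ is also finitely presented. By theorem \ref{main} and proposition \ref{MV}, for each of the two completions, one of these two groups fails to have property $(U_\sigma )$. Their free product is the required group.
\end{proof}

\end{document}
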